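\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\eproof}{\mbox{\ }\hfill $\Box$ \par \vskip 10pt}
\newcommand{\R}{{\bf R}}
\newcommand{\Sp}{{\mathbb S}}
\newcommand{\Ob}{{\cal O}}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{lemma}[Theorem]{Lemma}
\newtheorem{prop}[Theorem]{Proposition}
\newtheorem{corol}[Theorem]{Corollary}

\begin{document}

\title{On the first purely imaginary resonance of an obstacle}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We prove that among the smooth obstacles of given volume in $\R^d$, $d\ge3$ odd, the ball alone has its first purely imaginary Dirichlet resonance farthest from the origin. The proof rests on the sign of the single layer operator on the negative imaginary axis. It follows that in dimensions $3$ and $5$ the ball has the widest resonance-free strip. A second sharp inequality shows that for every $d\equiv1$ (mod $4$) the ball is determined by its Dirichlet resonances, as Hassell and Zworski proved for $d=3$.
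\end{abstract}

\section{Introduction and statement of results}

Let $d\ge3$ be odd. An obstacle $\Ob\subset\R^d$ is the closure of a non-empty bounded open set with smooth boundary, such that $\Omega=\R^d\setminus\Ob$ is connected. We write $|\Ob|$ for its volume, $B$ for the unit ball and $\Sp$ for the unit sphere. Let $\Delta_D$ be the Dirichlet Laplacian in $\Omega$. The resolvent $(-\Delta_D-\lambda^2)^{-1}:L^2_{comp}\to L^2_{loc}$ continues meromorphically from ${\rm Im}\,\lambda>0$ to ${\bf C}$. Its poles, the resonances, lie in ${\rm Im}\,\lambda<0$ (see \cite{DZ}). A resonance $-i\sigma$, $\sigma>0$, corresponds to an outgoing wave $e^{-\sigma t}u(x)$ which decays without oscillating. We are concerned with the slowest such wave, that is, with
$$\sigma_1(\Ob)=\min\{\sigma>0:\ -i\sigma\ \mbox{is a resonance}\}.$$

Put $\nu=(d-2)/2$ and let $I_\alpha$, $K_\alpha$ be the modified Bessel functions. The purely imaginary resonances of $B$ are given by
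$$K_{\nu+l}(\sigma)+(-1)^{l+(d-3)/2}\pi I_{\nu+l}(\sigma)=0,\quad l=0,1,\dots\eqno{(1.1)}$$
The quotient $I_\alpha/K_\alpha$ increases from $0$ to $\infty$ with $\sigma$ and decreases with $\alpha$. Hence $s_d:=\sigma_1(B)$ is the unique positive root of (1.1) with $l=1$ if $d\equiv3$ (mod $4$), and with $l=0$ if $d\equiv1$ (mod $4$). For example, $s_3=s_5=1$.

Lax and Phillips \cite{LP} proved that every obstacle has infinitely many purely imaginary resonances. Their comparison theorem gives $\sigma_1(\Ob)\le s_d/r$ whenever $\Ob$ contains a ball of radius $r$. We show that the inscribed ball can be replaced by the ball of the same volume.

\begin{Theorem}
Let $d\ge3$ be odd. Every obstacle $\Ob\subset\R^d$ satisfies
$$\sigma_1(\Ob)\le s_d\left(|B|/|\Ob|\right)^{1/d},\eqno{(1.2)}$$
with equality if and only if $\Ob$ is a ball.
\end{Theorem}

The obstacle may be trapping or disconnected. Bounds in the opposite direction do need geometric assumptions. Ralston \cite{R} showed that a star-shaped obstacle contained in a ball of radius $r$ has no resonances in ${\rm Im}\,\lambda>-1/r$. For $d=3,5$ this strip is optimal for the ball itself. Hintz and Zworski \cite{HZ} studied the uniqueness of the extremizer in Ralston's bound and computed the first variation of the resonance $-i$ of the unit ball in $\R^3$. Theorem 1.1 and Ralston's bound for the ball identify the widest strip at fixed volume.

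\begin{corol}
Let $d=3$ or $d=5$, and let $|\Ob|=\rho^d|B|$. Then
$$\inf\{|{\rm Im}\,\lambda|:\ \lambda\ \mbox{is a resonance of}\ \Ob\}\le1/\rho,\eqno{(1.3)}$$
with equality if and only if $\Ob$ is a ball.
\end{corol}

Suppose that the local energy norm of the waves with compactly supported data decays uniformly like $e^{-\alpha t}$. Taking the Laplace transform, one sees that there are no resonances in ${\rm Im}\,\lambda>-\alpha$. Thus in these dimensions $\alpha<1/\rho$ for every obstacle other than a ball.

We next turn to the inverse problem. Hassell and Zworski \cite{HaZ} proved that a connected obstacle in $\R^3$ with the Dirichlet resonances of a ball is a translate of that ball. Christiansen \cite{C} proved the Neumann analogue in all odd dimensions. Her argument does not extend to the Dirichlet problem. There the resonances leave two constants in the scattering determinant undetermined instead of one, and the term quadratic in the curvatures in the heat expansion has no sign. To our knowledge, the Dirichlet question has remained open for every odd $d\ge5$.

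We use a non-local invariant in place of the heat coefficients. Let $d\ge5$. Denote by $\phi$ and $\psi_j$ the continuous functions which are harmonic in $\Omega$, tend to zero at infinity, and equal $1$ and $x_j$, respectively, on $\Ob$. Set
$${\cal E}(\Ob)=\sum_{j=1}^d\int|\nabla(x_j\phi-\psi_j)|^2dx,\qquad{\cal V}(\Ob)=|\Ob|+\tfrac12{\cal E}(\Ob).\eqno{(1.4)}$$
Like the volume, ${\cal V}$ is invariant under translations and homogeneous of degree $d$.

\begin{Theorem}
Let $d\ge5$, $d\equiv1$ (mod $4$). Every obstacle $\Ob\subset\R^d$ satisfies
$$\sigma_1(\Ob)\le s_d\left({\cal V}(B)/{\cal V}(\Ob)\right)^{1/d},\eqno{(1.5)}$$
with equality if and only if $\Ob$ is a ball.
\end{Theorem}

We will see in Proposition 3.2 that the resonances determine ${\cal V}(\Ob)$. An obstacle with the resonances of a ball therefore gives equality in (1.5), and we obtain

\begin{corol}
Let $d\ge5$, $d\equiv1$ (mod $4$). An obstacle in $\R^d$ which has the same Dirichlet resonances as a ball, counted with multiplicity, is a translate of that ball.
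\end{corol}

We have not been able to prove Theorem 1.3 or Corollary 1.4 for $d\equiv3$ (mod $4$), $d\ge7$. In those dimensions the first purely imaginary resonance of the ball has $l=1$. Our test density is then built from the normal vector, and it detects only the volume.

Several tools below are classical. Test functions with prescribed level sets and the symmetrization of the capacitary potential go back to P\'olya and Szeg\H o \cite{PS} and Talenti \cite{T}. Lemma 2.3 is an inequality of Blaschke--Santal\'o type for a Laplace transform; related inequalities are proved in \cite{NT}, \cite{CFL}. The inequality $m\ge0$ in Lemma 2.4 is a case of a theorem of Clark and Laugesen \cite{CL}. The facts on Bessel functions can be found in \cite[Chapter 10]{N}.

\section{Proof of Theorem 1.1}

Throughout, $s=s_d$, $d\omega$ is the uniform probability measure on $\Sp$, and $n$ is the outer unit normal to $\partial\Ob$. For a kernel $G$ and a measure $f$ we write $\langle Gf,f\rangle=\iint G(x-x')\,df(x)df(x')$. Functions on $\partial\Ob$ are identified with measures by means of the surface measure.

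At $\lambda=-i\sigma$, $\sigma>0$, the continued free resolvent $R_0(\lambda)$ is the convolution with
$$H_\sigma=G_\sigma+(-1)^{(d-3)/2}J_\sigma,\eqno{(2.1)}$$
where $G_\sigma(x)=(2\pi)^{-d/2}(\sigma/|x|)^\nu K_\nu(\sigma|x|)$ is the kernel of $(\sigma^2-\Delta)^{-1}$ and
$$J_\sigma(x)=\pi(2\pi)^{-d/2}(\sigma/|x|)^\nu I_\nu(\sigma|x|)=c_d\,\sigma^{d-2}\int_\Sp e^{\sigma\omega\cdot x}d\omega,\quad c_d>0.\eqno{(2.2)}$$
The single layer operators on $\Sp$ with kernels $G_\sigma$ and $J_\sigma$ act on the spherical harmonics of degree $l$ as multiplication by
$$I_{\nu+l}(\sigma)K_{\nu+l}(\sigma)\quad\mbox{and}\quad(-1)^l\pi I_{\nu+l}(\sigma)^2,\eqno{(2.3)}$$
respectively. Both theorems will be deduced from the following

\begin{prop}
If $0<\sigma\le\sigma_1(\Ob)$, then $\langle H_\sigma f,f\rangle\ge0$ for all real $f\in L^2(\partial\Ob)$.
\end{prop}

{\it Proof.} Let $L(\lambda):H^{-1/2}(\partial\Ob)\to H^{1/2}(\partial\Ob)$ be the single layer operator with the kernel of $R_0(\lambda)$. It is entire in $\lambda$, $L(0)$ is coercive, and $L(\lambda)-L(0)$ is compact (see \cite{McL}). For the scalar product defined by $L(0)$, the operators $L(0)^{-1}L(-i\sigma)$ thus form a continuous family of self-adjoint compact perturbations of the identity. If the conclusion fails, there are $0<\sigma'<\sigma$ and $f\neq0$ with $L(-i\sigma')f=0$.

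The function $u=H_{\sigma'}*f$ solves $(\sigma'^2-\Delta)u=0$ off $\partial\Ob$ and vanishes on $\partial\Ob$. Hence it vanishes in $\Ob$, and by the jump relation it does not vanish identically in $\Omega$. It is also outgoing: if $\chi\in C_0^\infty$ equals $1$ near $\Ob$, then $(1-\chi)u=R_0(-i\sigma')[\Delta,\chi]u$. By \cite[Theorem 4.9]{DZ}, $-i\sigma'$ is a resonance. This contradicts $\sigma'<\sigma_1(\Ob)$.
\eproof

Balls give equality in (1.2). It therefore suffices to show that $\sigma_1(\Ob)\ge s(|B|/|\Ob|)^{1/d}$ forces $\Ob$ to be a ball.

\medskip
{\bf The case $d\equiv3$ (mod $4$).} Here $H_s=G_s+J_s$. After a dilation, $|\Ob|=|B|$ and $\sigma_1(\Ob)\ge s$. The function $w=H_s*1_\Ob$ is of class $C^1$ and satisfies $(s^2-\Delta)w=1_\Ob$ and $H_s*n_j=-\partial_jw$. By Proposition 2.1 and the divergence theorem,
$$0\le\sum_j\langle H_sn_j,n_j\rangle=-\int_\Ob\Delta w\,dx=|\Ob|-s^2\langle H_s1_\Ob,1_\Ob\rangle.\eqno{(2.4)}$$
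That $\Ob$ is a ball now follows from

\begin{prop}
Let $d\equiv3$ (mod $4$) and $|\Ob|=|B|$. Then
$$\langle H_s1_\Ob,1_\Ob\rangle\ge s^{-2}|B|,\eqno{(2.5)}$$
with equality only if $\Ob$ is a ball.
\end{prop}

For a continuous function $g>0$ on $\Sp$, put $e_g(x)=\int_\Sp e^{s\omega\cdot x}g(\omega)d\omega$. This function is positive and strictly convex, tends to infinity with $|x|$, and solves $\Delta e_g=s^2e_g$. To prove Proposition 2.2 we need

\begin{lemma}
If $\int_\Sp\log g\,d\omega=0$, then $|\{e_g\le t\}|\le|\{e_1\le t\}|$ for all $t$. If the two volumes are equal and positive, then $\{e_g\le t\}$ is a ball.
\end{lemma}

{\it Proof.} Suppose that the compact convex set $D=\{e_g\le t\}$ is non-empty. Let $x(\theta)$ be its support point in the direction $\theta\in\Sp$, and let $b=\int\theta\cdot x(\theta)d\theta$ be half its mean width. Fix $\theta_0\in\Sp$, and for a rotation $\varrho$ set
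$$f_\varrho(\omega)=g(\varrho\omega)\exp\left(s\omega\cdot\varrho^{-1}x(\varrho\theta_0)\right).$$
Then $\int f_\varrho\,d\omega=e_g(x(\varrho\theta_0))\le t$. Let $d\varrho$ be the Haar probability measure and $\bar x=\int\varrho^{-1}x(\varrho\theta_0)d\varrho$. We have $\int\log f_\varrho(\omega)\,d\varrho=s\omega\cdot\bar x$, so H\"older's inequality gives
$$e_1(\bar x)=\int\exp\left(\int\log f_\varrho\,d\varrho\right)d\omega\le\exp\int\log\left(\int f_\varrho\,d\omega\right)d\varrho\le t.$$
Since $|\bar x|\ge\theta_0\cdot\bar x=b$ and $e_1$ increases with $|x|$, we get $bB\subset\{e_1\le t\}$. Urysohn's inequality \cite{S} states that $|D|\le|bB|$, with equality for a convex body only if it is a ball.
\eproof

{\it Proof of Proposition 2.2.} Consider first the ball, and put $u_0=G_s*1_B$, $h_0=J_s*1_B$. By (2.3) and (1.1) with $l=1$, the gradient of $u_0+h_0$ vanishes on $\Sp$. Thus $u_0+h_0-s^{-2}$ solves the homogeneous Neumann problem for $s^2-\Delta$ in $B$, and so $u_0+h_0=s^{-2}$ in $B$. In particular, $B$ gives equality in (2.5).

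As a function of $|x|$, $h_0$ is increasing and convex. For $|x|\ge1$, $u_0$ is a positive multiple of $G_s$, hence decreasing and convex. Let $t_0$ be the value of $h_0$ on $\Sp$. It follows that $u_0=\Theta(h_0)$, where $\Theta$ is a positive, decreasing, convex $C^1$ function on $(0,\infty)$ which tends to zero at infinity, and
$$\Theta(t)+t=s^{-2}\quad\mbox{for}\ t\le t_0,\qquad\Theta(t)+t>s^{-2}\quad\mbox{for}\ t>t_0.\eqno{(2.6)}$$

For a general $\Ob$, put $F(\omega)=\int_\Ob e^{s\omega\cdot x}dx$ and $a=\exp\int\log F\,d\omega$. Let $a_0$ be the constant value of $F$ when $\Ob=B$, and let $c=c_ds^{d-2}$. Then $h_0=ca_0e_1$. The function $h=ca_0e_{a/F}$ satisfies $\int_\Ob h=ca_0a$. By Jensen's inequality,
$$\langle J_s1_\Ob,1_\Ob\rangle=c\int F(\omega)F(-\omega)d\omega\ge ca^2\ge2\int_\Ob h\,dx-ca_0^2.$$
With $Q(u)=\int(|\nabla u|^2+s^2u^2)dx$, we also have $\langle G_s1_\Ob,1_\Ob\rangle\ge2\int_\Ob u-Q(u)$ for all $u\in H^1(\R^d)$. Taking $u=\Theta(h)$ yields
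$$\langle H_s1_\Ob,1_\Ob\rangle\ge2\int_\Ob(\Theta(h)+h)\,dx-Q(\Theta(h))-ca_0^2,\eqno{(2.7)}$$
and this is an equality for $\Ob=B$.

We claim that $Q(\Theta(h))\le Q(\Theta(h_0))$, which also shows that $\Theta(h)\in H^1$. Since $\Delta h=s^2h$, we have $\int_{h=t}|\nabla h|=s^2\int_{h<t}h$. The coarea formula then gives
$$Q(\Theta(h))=s^2\int\Xi(h)\,dx,\qquad\Xi(t)=\Theta(t)^2+t\int_t^\infty\Theta'(\tau)^2d\tau,\eqno{(2.8)}$$
and likewise for $h_0$. By convexity, $\int_t^\infty\Theta'^2\le|\Theta'(t)|\Theta(t)$ and $t|\Theta'(t)|\le2\Theta(t/2)$. Hence $\Xi'\le\Theta\Theta'<0$ and $\Xi(\infty)=0$. Therefore
$$\int\Xi(h)\,dx=\int_0^\infty|\Xi'(t)|\,|\{h\le t\}|\,dt,$$
and the claim follows from Lemma 2.3.

By (2.6) and the claim, the right-hand side of (2.7) is at least its value for $B$. This proves (2.5). If equality holds, (2.6) forces $\Ob\subset\{h\le t_0\}$. By Lemma 2.3 the latter set has volume at most $|B|=|\Ob|$. So it coincides with $\Ob$, and by the same lemma it is a ball.
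\eproof

{\bf The case $d\equiv1$ (mod $4$).} Here $d\ge5$ and $H_\sigma=G_\sigma-J_\sigma$. We will apply Proposition 2.1 to the equilibrium measure. Dilate $\Ob$ so that its capacity $\int|\nabla\phi|^2$ equals that of $B$, which is $C:=d(d-2)|B|$. After a translation,
$$-\Delta\phi=C\mu,\qquad\phi(x)=\int|x-x'|^{2-d}d\mu(x'),\qquad\int x\,d\mu=0,\eqno{(2.9)}$$
where $\mu$ is a probability measure with smooth density on $\partial\Ob$. At infinity,
$$\phi=|x|^{2-d}+O(|x|^{-d}),\qquad\nabla\phi=\nabla|x|^{2-d}+O(|x|^{-d-1}).$$
For $B$ the corresponding objects are $\phi_0=\min(1,|x|^{2-d})$ and $\mu_0=d\omega$, and $\int\phi_0^2=\frac{2(d-2)}{d-4}|B|$. Write $|\Ob|=r_0^d|B|$ and set
$$z=1-r_0^d,\quad\zeta=r_0^{2-d}-1,\quad m=\int|x|^2d\mu-1,\quad\eta=\frac1{|B|}\int(\phi_0^2-\phi^2)\,dx.\eqno{(2.10)}$$

\begin{lemma}
The symmetric decreasing rearrangement of $\phi$ satisfies $\phi^*\le\phi_0$. The numbers (2.10) are non-negative, and $z=0$ only if $\Ob$ is a ball. Moreover,
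$$\eta\le\tfrac12(d-2)m+2\zeta.\eqno{(2.11)}$$
\end{lemma}

{\it Proof.} For $0<t<1$ define $r(t)$ by $|\{\phi>t\}|=r(t)^d|B|$. For almost all $t$ we have $\int_{\phi=t}|\nabla\phi|=C$. The isoperimetric, Cauchy--Schwarz and coarea formulas then give
$$(d|B|r^{d-1})^2\le C\,d|B|r^{d-1}|r'|,\quad\mbox{that is,}\quad(r^{2-d})'\ge1.$$
Since $r^{2-d}$ is monotone, $r(t)^{2-d}-t$ is non-decreasing. Its limits at $0$ and $1$ are $0$ and $\zeta$. Hence $\zeta\ge0$ and
$$\phi_0-\zeta\le\phi^*\le\phi_0.\eqno{(2.12)}$$
If $\zeta=0$, then almost all the sets $\{\phi>t\}$ are balls, and so is their intersection $\Ob$.

Put $\delta(t)=\int(\phi_0-t)_+-\int(\phi-t)_+$, so that $|B|\eta=2\int_0^1\delta(t)dt$. By (2.12),
$$0\le\delta(t)\le\zeta|\{\phi_0>t\}|\le\zeta|B|t^{-2}.$$
Next, $\min(\phi,t)$ is the potential of a probability measure $\mu_t$. In particular $\int|x|^{2-d}d\mu_t\le t$, and Jensen's inequality gives $\int|x|^2d\mu_t\ge t^{-2/(d-2)}$. Pairing the identity $\Delta(\phi-t)_+=C(\mu_t-\mu)$ with $|x|^2$, we find
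$$2d\int(\phi-t)_+dx\ge C\left(t^{-2/(d-2)}-1-m\right),$$
with equality for $B$. Thus $\delta(t)\le Cm/(2d)$, and in particular $m\ge0$. Using this bound for $t<1/2$ and the previous one for $t>1/2$ gives (2.11).
\eproof

The next lemma compares $\mu$ with the uniform measure on the sphere.

\begin{lemma}
There is a probability measure $P$ on $\Sp\times\partial\Ob$, with marginals $\mu_0$ and $\mu$, such that
$$\int\theta\cdot x\,dP(\theta,x)\ge1-\frac z{2d}.\eqno{(2.13)}$$
\end{lemma}

{\it Proof.} Let $R\gg1$. The uniform probability measure $\mu^R$ on $R\Sp$ has the potential $\phi^R=\min(R^{2-d},|x|^{2-d})$. If $\chi$ is compactly supported and $|\nabla\chi|\le1$, then
$$\int\chi\,d(\mu-\mu^R)=\frac1C\int\nabla\chi\cdot\nabla(\phi-\phi^R)\,dx\le\frac1C\int_{|x|<R}|\nabla\phi|\,dx+O(R^{-1}).$$

Let $t=\min_{|x|\le R}\phi$ and $\rho=t^{-1/(d-2)}=R+O(R^{-1})$. Put $\Lambda(\tau)=(d-2)\tau^{(d-1)/(d-2)}$, so that $|\nabla\phi_0|=\Lambda(\phi_0)$ outside $B$. We have
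$$2\int_{|x|<R}|\nabla\phi|\,dx\le\int_{t\le\phi<1}\frac{|\nabla\phi|^2}{\Lambda(\phi)}\,dx+\int_{t\le\phi<1}\Lambda(\phi)\,dx.$$
By the coarea formula the first term equals $C\int_t^1d\tau/\Lambda(\tau)=C(\rho-1)$. Since $\phi^*\le\phi_0$, the second is at most
$$\int_{\phi_0\ge t}\Lambda(\phi_0)\,dx-(d-2)|\Ob|=C(\rho-1)+Cz/d.$$

By the Kantorovich--Rubinstein duality \cite{V}, there is a measure $P_R$ with marginals $\mu_0$ and $\mu$ such that
$$\int|x-R\theta|\,dP_R\le R-1+\frac z{2d}+O(R^{-1}).$$
As $\theta\cdot x\ge R-|x-R\theta|$, any weak limit point of $P_R$, $R\to\infty$, satisfies (2.13).
\eproof

Set $\gamma(\sigma)=(d-2)I_\nu(\sigma)K_\nu(\sigma)$ and $\kappa(\sigma)=\pi I_\nu(\sigma)/K_\nu(\sigma)$. By (2.3) and (1.1),
$$C\langle G_\sigma\mu_0,\mu_0\rangle=\gamma(\sigma),\qquad C\langle J_\sigma\mu_0,\mu_0\rangle=\gamma(\sigma)\kappa(\sigma),\qquad\kappa(s)=1.$$
In particular $\gamma$ is decreasing and $\gamma\le1$. With $\varepsilon=\sigma^2/d^2$, define
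$$p(\sigma)=\frac{\sigma^2}d\,\frac{1-\varepsilon}{1+\varepsilon}\,m-\varepsilon^2z,\qquad q(\sigma)=\frac{\sigma^2\eta}{d(d-2)\gamma(\sigma)}.\eqno{(2.14)}$$

\begin{prop}
For $0<\sigma<d$ we have
$$C\langle G_\sigma\mu,\mu\rangle\le\gamma(\sigma)(1+q(\sigma)),\eqno{(2.15)}$$
$$C\langle J_\sigma\mu,\mu\rangle\ge\gamma(\sigma)\kappa(\sigma)(1+p(\sigma)).\eqno{(2.16)}$$
\end{prop}

{\it Proof.} The Fourier transform and (2.9) give
$$C\langle G_\sigma\mu,\mu\rangle=1-\frac{\sigma^2}C\int\phi^2dx+\frac{\sigma^4}C\langle G_\sigma\phi,\phi\rangle.\eqno{(2.17)}$$
By the Riesz rearrangement inequality \cite{LL} and Lemma 2.4, $\langle G_\sigma\phi,\phi\rangle\le\langle G_\sigma\phi_0,\phi_0\rangle$. Subtracting the identity (2.17) for $B$, we get (2.15).

For (2.16), write $\int_\Sp e^{\sigma\omega\cdot x}d\omega=j(|x|^2)$. The power series $j$ has positive coefficients, so $j$ is convex on $[0,\infty)$. By the divergence theorem,
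$$j'(|x|^2)=\frac{\sigma^2}{2d|B|}\int_Be^{\sigma\xi\cdot x}d\xi.$$
On $L^2(\Sp,d\omega)$ the kernel $e^{t\omega\cdot\theta}$ acts on the harmonics of degree $l$ as multiplication by $i_l(t)=\Gamma(\nu+1)(2/t)^\nu I_{\nu+l}(t)$. The kernel $b(\theta,\theta')=j'(|\theta-\theta'|^2)$ therefore acts on them as multiplication by
$$b_l=(-1)^l\frac{\sigma^2}{2d|B|}\int_Bi_l(\sigma|\xi|)^2d\xi.$$
The recurrence $I_\alpha(t)-I_{\alpha+2}(t)=2(\alpha+1)t^{-1}I_{\alpha+1}(t)$ gives $i_{l+1}(t)\le(t/d)i_l(t)$. Consequently, with $\beta=\sigma I_{\nu+1}(\sigma)/I_\nu(\sigma)$,
$$|b_{l+1}|\le\varepsilon|b_l|,\qquad\frac{\sigma^2}{d(1+\varepsilon)}\le\beta\le\frac{\sigma^2}d.\eqno{(2.18)}$$

Denote by ${\bf E}$ the integral over $(\theta,x)$ and $(\theta',x')$ with respect to $P\otimes P$. We have ${\bf E}\,j(\tau|\theta-\theta'|^2)=i_0(\sigma\sqrt\tau)^2$. Differentiating at $\tau=1$ gives
$$2(b_0-b_1)={\bf E}\,b\,|\theta-\theta'|^2=\beta\,i_0(\sigma)^2.\eqno{(2.19)}$$
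By the convexity of $j$,
$${\bf E}\,j(|x-x'|^2)\ge i_0(\sigma)^2+{\bf E}\,b\,\left(|x-x'|^2-|\theta-\theta'|^2\right).$$

Let $\bar x(\theta)$ be the conditional mean of $x$ given $\theta$, and expand $\bar x=\sum\bar x_l$ in spherical harmonics. By (2.9), $\bar x_0=0$. Also $\sum\|\bar x_l\|^2\le1+m$. By (2.13) and the Cauchy--Schwarz inequality, $T:=\|\bar x_1\|^2\ge1-z/d$. Since $b_2\ge0$ and $b_l\le b_2$ for $l\ge2$,
$${\bf E}\,b\,|x-x'|^2=2b_0(1+m)-2\sum_{l\ge1}b_l\|\bar x_l\|^2\ge2b_0(1+m)-2b_1T-2b_2(1+m-T).$$
Hence
$${\bf E}\,j(|x-x'|^2)-i_0(\sigma)^2\ge2(b_0-b_2)m-2(b_2-b_1)z/d.$$
By (2.18), $0\le b_2-b_1\le\varepsilon(b_0-b_1)$. In view of (2.19), the right-hand side above is thus at least
$$\beta\,i_0(\sigma)^2\left((1-\varepsilon)m-\varepsilon z/d\right)\ge i_0(\sigma)^2p(\sigma).$$
This is (2.16).
\eproof

We also need to locate $s$.

\begin{lemma}
For $d\equiv1$ (mod $4$), $d\ge5$, we have
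$$0.325<\frac s{d-2}<\frac1e,\qquad\gamma(s)>0.7.\eqno{(2.20)}$$
For $d=5$, $s=1$ and $\gamma(s)=6e^{-2}$.
\end{lemma}

{\it Proof.} The case $d=5$ follows from $I_{3/2}(1)=\sqrt{2/\pi}\,e^{-1}$ and $K_{3/2}(1)=\sqrt{2\pi}\,e^{-1}$. Let $d\ge9$, so that $\nu\ge7/2$. Write $K_\nu(\sigma)=\frac12\Gamma(\nu)(2/\sigma)^\nu k(\sigma)$, where
$$k(\sigma)=\frac1{\Gamma(\nu)}\int_0^\infty e^{-t-\sigma^2/4t}\,t^{\nu-1}dt.$$
Jensen's inequality and the power series of $i_0$ give
$$e^{-\sigma^2/(4(\nu-1))}\le k(\sigma)\le1,\qquad1+\frac{\sigma^2}{4(\nu+1)}\le i_0(\sigma)\le e^{\sigma^2/(4(\nu+1))}.$$
By Stirling's formula,
$$\kappa(\sigma)=\left(\frac{e\sigma}{2\nu}\right)^{2\nu}e^{-\vartheta}\,\frac{i_0(\sigma)}{k(\sigma)},\qquad0<\vartheta<\frac1{6\nu}.$$
At $\sigma=2\nu/e$ this gives $\kappa>1.36\,e^{-1/21}>1$. At $\sigma=0.65\nu$ it gives
$$\frac{\log\kappa}{2\nu}\le\log(0.325e)+\frac{0.325^2\nu^2}{\nu^2-1}<-0.123+0.116<0.$$
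Since $\kappa$ is increasing, the bounds for $s$ follow. Finally, (2.17) for $B$ yields
$$\gamma(s)\ge1-\frac{2s^2}{d(d-4)}\ge1-\frac{98}{45e^2}>0.7.$$
\eproof

The kernel $G_\sigma$ decreases with $\sigma$, while $\sigma^{2-d}J_\sigma$ increases. If $s\le\sigma\le\sigma_1(\Ob)$, Proposition 2.1 therefore gives
$$(\sigma/s)^{d-2}\langle J_s\mu,\mu\rangle\le\langle J_\sigma\mu,\mu\rangle\le\langle G_\sigma\mu,\mu\rangle\le\langle G_s\mu,\mu\rangle.$$
Together with Proposition 2.6, this leads to
$$(\sigma/s)^{d-2}(1+p(s))\le1+q(s),\qquad s\le\sigma\le\sigma_1(\Ob).\eqno{(2.21)}$$

Suppose now that $\sigma_1(\Ob)\ge s/r_0$. Then (2.21) gives $(1+\zeta)(1+p(s))\le1+q(s)$. By (2.20), $\varepsilon=s^2/d^2<1/6$, and so $(1-\varepsilon)/(1+\varepsilon)>5/7>1/(2\gamma(s))$. Moreover,
$$\frac{s^2}{(d-2)^2\gamma(s)}<\frac1{0.7e^2}<0.194.\eqno{(2.22)}$$
Hence, by (2.11),
$$q(s)\le\frac{s^2m}{2d\gamma(s)}+0.4\,\zeta\le p(s)+\varepsilon^2z+0.4\,\zeta.$$
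It follows that $\zeta(1+p(s))\le\varepsilon^2z+0.4\,\zeta$. But $p(s)\ge-1/36$ and $z=1-(1+\zeta)^{-d/(d-2)}\le2\zeta$. Thus $\zeta=0$, and $\Ob$ is a ball by Lemma 2.4. This completes the proof of Theorem 1.1.
\eproof

\section{Proof of Theorem 1.3}

We keep the normalization (2.9) and the notation of the second case above. Let ${\cal P}=\sum_j\int|\nabla\psi_j|^2dx$.

\begin{prop}
We have
$${\cal E}(\Ob)=d\int\phi^2dx+C(1+m)-{\cal P},\eqno{(3.1)}$$
$${\cal E}(\Ob)\le4\int_\Omega\phi^2dx,\qquad{\cal E}(\Ob)\le\frac4{(d-2)^2}\left(C(1+m)+d\int\phi^2dx\right).\eqno{(3.2)}$$
For $\Ob=B$ both inequalities are equalities, and ${\cal E}(B)=\frac{4d}{d-4}|B|$.
\end{prop}

{\it Proof.} The functions $\chi_j=x_j\phi-\psi_j$ vanish on $\Ob$ and solve $\Delta\chi_j=2\partial_j\phi$ in $\Omega$. They are $O(|x|^{3-d})$ with gradients $O(|x|^{2-d})$. Since $d\ge5$, the integrations by parts below produce no terms at infinity. We have $\int\nabla\chi_j\cdot\nabla\psi_j=0$ and
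$$\int|\nabla(x_j\phi)|^2dx=\int\phi^2dx+C\int x_j^2\,d\mu,$$
which proves (3.1).

With $\chi=(\chi_1,\dots,\chi_d)$, we have ${\cal E}=2\int_\Omega\phi\,{\rm div}\chi\,dx$. By Plancherel's theorem, $\|{\rm div}\chi\|^2_{L^2}\le{\cal E}$. The first inequality in (3.2) follows by Cauchy--Schwarz.

For the second, put $N=\iint|x-x'|^{4-d}d\mu d\mu$. Since $-\Delta|x|^{4-d}=2(d-4)|x|^{2-d}$, we have
$$CN=2(d-4)\int\phi^2dx.\eqno{(3.3)}$$
Since $\phi=1$ on $\partial\Ob$, we also have $\iint x\cdot x'\,|x-x'|^{2-d}d\mu d\mu=1+m-N/2$. Let $v_j(x)=\int x'_j|x-x'|^{2-d}d\mu(x')$. For every real $\tau$,
$$0\le\sum_j\int|\nabla(\psi_j-\tau v_j)|^2dx={\cal P}-2\tau C(1+m)+\tau^2C(1+m-N/2).$$
Taking $\tau=d/(d-2)$ and using (3.1) and (3.3) gives the second inequality. For $B$ we have $\psi_j=x_j|x|^{-d}$ in $\Omega$, so ${\cal P}=d^2|B|$, and the last assertions follow by substitution.
\eproof

Put $w=(d-4)/(3d-4)$, so that ${\cal V}(B)=|B|/w$, and let $X={\cal V}(\Ob)/{\cal V}(B)-1$. The two inequalities (3.2) become
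$$X\le w(z-2\eta),\qquad X\le w\left(-z+\frac{2d}{d-2}\,m-\frac{2d}{(d-2)^2}\,\eta\right).\eqno{(3.4)}$$
Averaging them with the weights $9/20$ and $11/20$, we get
$$X\le\frac w{10}\left(-z+\frac{11d}{d-2}\,m-\left(9+\frac{11d}{(d-2)^2}\right)\eta\right).\eqno{(3.5)}$$

Balls give equality in (1.5). So it suffices to assume $\sigma_1(\Ob)\ge\sigma_*:=s(1+X)^{-1/d}$ and to deduce $z=0$. We first show that there are numbers $\sigma$ and $A$ with
$$(1+w)^{-1/d}s\le\sigma\le s,\qquad1\le A\le\frac5{4\gamma(s)},\qquad p(\sigma)\le q(\sigma)+A\,\frac{d-2}d\,X.\eqno{(3.6)}$$
If $X\le0$, then $\sigma_*\ge s$, and (2.21) gives
$$1+p(s)\le(1+q(s))(1+X)^{(d-2)/d}\le1+q(s)+\frac{d-2}d\,X.$$
In this case we take $\sigma=s$ and $A=1$.

If $X>0$, we take $\sigma=\sigma_*$. The first inequality in (3.4) shows that $X<w<1/3$ and $\eta<1/2$. Hence $q(\sigma)<0.1$ by (2.22) and the monotonicity of $\gamma$. The Wronskian of $I_\nu$ and $K_\nu$ gives $t\kappa'(t)/\kappa(t)=(d-2)/\gamma(t)$. As $\gamma(t)\ge\gamma(s)$ for $t\le s$, it follows that
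$$\kappa(\sigma)\ge(1+X)^{-a},\qquad a=\frac{d-2}{d\gamma(s)}<\frac{10}7.$$
Propositions 2.1 and 2.6 now yield
$$1+p(\sigma)\le(1+q(\sigma))(1+X)^a\le1+q(\sigma)+1.1\,(4/3)^{3/7}aX.$$
Since $1.1\,(4/3)^{3/7}<5/4$, (3.6) holds with $A=5/(4\gamma(s))$.

Inserting (2.14) and (3.5) in (3.6), we obtain
$$c_1z+c_2\eta+c_3m\le0,\eqno{(3.7)}$$
where
$$c_1=\frac{Aw(d-2)}{10d}-\frac{\sigma^4}{d^4},\qquad c_2=\frac{Aw(d-2)}{10d}\left(9+\frac{11d}{(d-2)^2}\right)-\frac{\sigma^2}{d(d-2)\gamma(\sigma)},$$
$$c_3=\frac{\sigma^2}d\,\frac{d^2-\sigma^2}{d^2+\sigma^2}-\frac{11Aw}{10}.$$
In view of the ranges of $\sigma$ and $A$, these coefficients are positive provided that
$$\frac{s^4}{d^3(d-2)}<\frac w{10},\qquad\frac{s^2}{(d-2)^2\gamma(s)}<\frac w{10}\left(9+\frac{11d}{(d-2)^2}\right),\eqno{(3.8)}$$
$$(1+w)^{-2/d}\,\frac{s^2}d\,\frac{d^2-s^2}{d^2+s^2}>\frac{11w}{8\gamma(s)}.\eqno{(3.9)}$$
We check these conditions by means of Lemma 2.7.

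For $d=5$ we have $w=1/11$. The inequalities (3.8) read $1/375<1/110$ and $e^2/54<68/495$. The latter holds because $e^2/54<0.137<68/495$. In (3.9) the left-hand side is $\frac{12}{65}(11/12)^{2/5}>0.17$, and the right-hand side is $e^2/48<0.16$.

For $d\ge9$ we have $5/23\le w<1/3$. The first inequality in (3.8) follows from $e^{-4}<1/46$, and the second from (2.22) and $0.194<9/46$. Furthermore,
$$(1+w)^{-2/d}s^2>(3/4)^{2/9}\,0.325^2(d-2)^2>0.099\,(d-2)^2.$$
If $d=9$, then $s^2/d^2<0.082$. So the left-hand side of (3.9) exceeds $0.099\cdot\frac{49}9\cdot0.84>0.45$, while the right-hand side is less than $0.43$. If $d\ge13$, the left-hand side exceeds $0.099\cdot\frac{121}{13}\cdot0.76>0.69$, while the right-hand side is less than $0.66$.

Thus $c_1,c_2,c_3>0$. By (3.7) and Lemma 2.4, $z=0$ and $\Ob$ is a ball.
\eproof

The radius of a ball is determined by $\sigma_1$. Corollary 1.4 therefore follows from Theorem 1.3 and

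\begin{prop}
Let $d\ge5$ be odd. If two obstacles $\Ob_1$, $\Ob_2$ have the same resonances, counted with multiplicity, then ${\cal V}(\Ob_1)={\cal V}(\Ob_2)$.
\end{prop}

{\it Proof.} Let $S(\lambda)$ be the scattering matrix of an obstacle $\Ob$, normalized to be the identity in the free case. Define the smooth function $\xi$ on $[0,\infty)$ by $\det S(\lambda)=e^{-2\pi i\xi(\lambda)}$, $\xi(0)=0$. We use two known facts. First, the resonances determine $\det S$ up to a factor $e^{ig}$, where $g$ is a polynomial of degree at most $d$ (Zworski \cite{Z}; see also \cite{HaZ}, \cite{C}). Second, by Melrose \cite{M},
$$\xi(\lambda)=(2\pi)^{-d}|B||\Ob|\lambda^d+O(\lambda^{d-1}),\quad\lambda\to+\infty.\eqno{(3.10)}$$
We will show that
$$\xi(\lambda)=(2\pi)^{-d}|B|\left(\frac d2\,\lambda^{d-2}\int|\nabla\phi|^2dx-\frac12\,{\cal E}(\Ob)\lambda^d\right)+O(\lambda^{d+1}),\quad\lambda\to0^+.\eqno{(3.11)}$$
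This suffices. Indeed, $\xi_1-\xi_2$ is a polynomial of degree at most $d$. Computing its coefficient of $\lambda^d$ from (3.10) and from (3.11) gives $|\Ob_1|-|\Ob_2|=-\frac12({\cal E}(\Ob_1)-{\cal E}(\Ob_2))$.

By scaling and translation, we may assume (2.9) in proving (3.11). Let $e_\omega(x)=e^{i\lambda\omega\cdot x}$. For small $\lambda>0$ the operator $L(\lambda)$ from the proof of Proposition 2.1 is invertible, and the wave scattered by $e_\omega$ is the single layer potential of $-L(\lambda)^{-1}e_\omega$. Hence $S(\lambda)-I$ is the operator on $L^2(\Sp,d\omega)$ with the smooth kernel
$$-\pi i\,(2\pi)^{-d}d|B|\,\lambda^{d-2}\left(L(\lambda)^{-1}e_{\omega'},e_\omega\right)_{L^2(\partial\Ob)}.$$
Its trace norm is $O(\lambda^{d-2})$, and $2(d-2)\ge d+1$. Therefore
$$\xi(\lambda)=(2\pi)^{-d}|B|\,\frac d2\,\lambda^{d-2}\int_\Sp\left(L(\lambda)^{-1}e_\omega,e_\omega\right)d\omega+O(\lambda^{d+1}).$$

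Now $L(\lambda)=L(0)+\lambda^2L_2+O(\lambda^3)$, where $L_2$ has the kernel $|x-x'|^{4-d}/(2(d-4)C)$. We have $L(0)^{-1}1=C\mu$ and $\sum_j(L(0)^{-1}x_j,x_j)={\cal P}$. By (3.3), $(L_2C\mu,C\mu)=\int\phi^2$. Expanding $e_\omega$ in powers of $\lambda$ and using $\int\omega_j\,d\omega=0$, $\int\omega_j\omega_k\,d\omega=\delta_{jk}/d$, we obtain
$$\int_\Sp\left(L(\lambda)^{-1}e_\omega,e_\omega\right)d\omega=C-\lambda^2\left(\int\phi^2dx+\frac{C(1+m)-{\cal P}}d\right)+O(\lambda^3).$$
By (3.1), whose proof is valid for all $d\ge5$, the expression in parentheses equals ${\cal E}(\Ob)/d$. This proves (3.11).
\eproof

\end{document}
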